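\documentclass{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nz}{\mathbb{N}_0}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\hV}{\hat V}
\newcommand{\hH}{\hat H}
\newcommand{\hs}{\hat s}
\newcommand{\hatt}{\hat t}
\newcommand{\hpsi}{\hat\psi}
\newcommand{\hD}{\hat\Delta}
\newcommand{\cV}{\mathcal{V}}

\title{Isospectral rational potentials on the line are Darboux equivalent}
\author{Claude}
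\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rational Darboux transformations are the standard source of isospectral Sturm--Liouville problems with rational coefficients. We prove that for confining Schr\"odinger operators on the real line there is no other source. If two such operators with rational potentials share all but finitely many eigenvalues, then, after a translation and possibly a reflection, they are joined by a finite chain of rational Darboux transformations. Nothing is assumed about solvability, symmetry or monodromy. It follows that these potentials have no non-trivial rational isospectral deformations, and that a polynomial potential with no quasi-rational formal eigenfunction is determined by a single spectrum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The eigenvalues of a Sturm--Liouville problem do not determine its coefficients. A second sequence of data is needed, such as another spectrum \cite{Bo46} or the norming constants, and each norming constant can be varied separately. For a Schr\"odinger operator $-D^2+V$ with a real bound state $\psi$, this is done by the confluent Darboux transformation, or double commutation \cite{AM80,GT96},
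\[
 V\longmapsto V-2D^2\log\Big(1+t\int_{-\infty}^x\psi^2\Big),\qquad t>0 .
\]
Isospectral classes of smooth potentials are therefore infinite-dimensional \cite{MT82}.

Few members of such a class are elementary functions. Garc\'ia-Ferrero, G\'omez-Ullate, Milson and Munday \cite{GGMM} used the fact that, for the Gegenbauer operator with half-integer parameter, the corresponding integrals are polynomials. They obtained isospectral deformations with rational coefficients and any number of real parameters. Their operators are exceptional, and every exceptional operator arises from a classical one by rational Darboux transformations \cite{GFGM19,GFGM24}. That theorem rests on the existence of infinitely many polynomial eigenfunctions, so it says nothing about operators that are not exactly solvable.

Here we ask whether solvability matters at all: \emph{if two operators with rational coefficients have the same spectrum, must they be related by rational Darboux transformations?}

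We answer this question for Schr\"odinger operators on the line. Let
\[
 H=-D^2+V(x),\qquad \hH=-D^2+\hV(x),\qquad x\in\R,
\]
where $V$ and $\hV$ are real rational functions without real poles that tend to $+\infty$ as $x\to\pm\infty$. Our main result, Theorem~\ref{thm:main}, says that $H$ and $\hH$ share all but finitely many eigenvalues if and only if, after a change of variable $x\mapsto\pm x+c$ in $\hV$,
\[
 AH=\hH A,\qquad A=(D-m_N)\cdots(D-m_1),
\]
where every $m_j$ is a rational function and every factor is a Darboux transformation. The potentials may have any degree at infinity and any number of complex poles, of any order and with any monodromy. The theorem and its proof have the following consequences.
\begin{enumerate}
\item If $H$ has no formal eigenfunction with rational logarithmic derivative, its spectrum determines $V$ among all such rational potentials, up to translation and reflection. This applies to all polynomials of degree at least four outside an explicit countable union of hypersurfaces.
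\item If $V$ has degree at least four, then up to translation only finitely many rational potentials share all but finitely many eigenvalues with it.
\item Every continuous isospectral family of such potentials consists of translates. The deformations of \cite{GGMM} thus have no counterpart on the line, solvable or not.
\item In degree at least four, the small-time expansion of the heat trace already determines the spectrum.
\end{enumerate}

To our knowledge the theorem is new even for polynomial potentials. In that case Shin \cite{Sh04,Sh05} recovered some of the higher coefficients from the leading eigenvalue asymptotics. Other uniqueness theorems require more information, such as the potential on a half-line \cite{GS00} or the spectrum for all small values of Planck's constant \cite{CdV11}. On the algebraic side, Duistermaat and Gr\"unbaum \cite{DG86} and Oblomkov \cite{Ob99} obtained Darboux equivalence to the free operator and to the harmonic oscillator from the assumption of trivial monodromy.

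The proof uses the Stokes multipliers at $x=\infty$, regarded as entire functions of the energy. Their theory for polynomial potentials is due to Sibuya \cite{Si75}, and the functional relations among them underlie the work of Dorey and Tateo \cite{DT99}. We are guided by Voros's principle \cite{Vo83} that a divergent high-energy series encodes its own exponentially small corrections. The amplitude with which the spectral determinant oscillates gives, to all orders, the product of two Stokes multipliers, one from each end of the line. We show that this asymptotic information determines the product exactly, that the two factors can be separated, and that a single factor determines the potential up to Darboux transformations. The complex poles never have to be analysed.

Section~\ref{sec:darboux} recalls rational Darboux transformations and reduces Darboux equivalence to the existence of a local intertwining operator. Section~\ref{sec:stokes} estimates the Stokes multipliers and builds an intertwining operator from one of them. Section~\ref{sec:det} recovers the Stokes multipliers from the spectral determinant. The main theorems are stated and proved in Section~\ref{sec:main}, and Section~\ref{sec:examples} contains examples.

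The restriction to the whole line cannot simply be dropped. On the half-line the potentials $x^2+\ell(\ell+1)x^{-2}-2\ell$, $\ell\geq1$, are all isospectral, although a rational Darboux transformation changes the exponents at the origin only by integers. Less obvious spectral equivalences between sextic potentials were found by Dorey, Dunning and Tateo \cite{DDT01}. We obtain no result for a finite interval with regular singular endpoints, which is the setting of \cite{GGMM}, because the proof needs an irregular singularity at the ends.

\subsection*{Notation}

We write $\Nz=\{0,1,2,\dots\}$, $D=d/dx$ and $\Wr[f,g]=fg'-f'g$. A function is \emph{quasi-rational} if its logarithmic derivative is rational. A \emph{formal eigenfunction} is any non-zero solution of $H\psi=\la\psi$, $\la\in\CC$. Objects attached to a second potential $\hV$ carry a hat.

A rational potential is \emph{confining} if it is real, has no real poles and tends to $+\infty$ at both ends of the line. Then $V\sim\kappa x^d$ with $\kappa>0$ and $d\ge2$ even. We call $d$ the \emph{degree} of $V$. The operator $H$ is self-adjoint in $\mathrm L^2(\R)$, with simple discrete spectrum.

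We put $\varphi=\arg\la$ and $k=\la^{1/2}$. An estimate \emph{in an open sector} is meant for large $|\la|$, uniformly on every closed subsector. A function is \emph{flat} if it is $O(|\la|^{-N})$ for every $N$. The letter $\eta$ denotes small positive constants.

\section{Darboux transformations and intertwining operators}
\label{sec:darboux}

We use the notion of Darboux transformation of \cite{GFGM19,GGMM}, specialized to Schr\"odinger operators.

\begin{definition}
Let $H_j=-D^2+V_j$ with $V_j\in\CC(x)$. We call $H_0\to H_1\to\dots\to H_N$, $N\in\Nz$, a \emph{rational Darboux transformation} if there are $m_j\in\CC(x)$ such that
\[
 (D-m_j)H_{j-1}=H_j(D-m_j),\qquad j=1,\dots,N.
\]
In this case $V_0$ and $V_N$ are \emph{Darboux equivalent}.
\end{definition}

The condition means that $V_{j-1}=m_j^2+m_j'+\la_j$ and $V_j=m_j^2-m_j'+\la_j$ for some $\la_j\in\CC$. Thus $\exp\int m_j$ is a quasi-rational formal eigenfunction of $H_{j-1}$, and the step is reversed by changing the sign of $m_j$. The $\la_j$ need not be distinct, so confluent transformations are included. The intermediate potentials may be complex or have real poles.

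The next proposition is of a familiar kind; compare \cite{DG86,GFGM19}.

\begin{prop}\label{prop:local}
Let $V,\hV\in\CC(x)$. Suppose that $AH=\hH A$ for a non-zero differential operator $A$ with holomorphic coefficients on some disc. Then $V$ and $\hV$ are Darboux equivalent.
\end{prop}

\begin{proof}
Choose $A=\sum_{j=0}^Na_jD^j$ of least order. The coefficients of $D^{j+1}$ in $\hH A-AH$ give
\begin{equation}\label{eq:rec}
 a_N'=0,\qquad 2a_j'=-a_{j+1}''+\sum_{l>j}b_{jl}a_l,\quad j<N,
\end{equation}
where the $b_{jl}$ are linear combinations of $\hV$, $V$ and the derivatives of $V$. We may take $a_N=1$, and then $A$ is unique by minimality. By \eqref{eq:rec}, the $a_j$ are iterated integrals of rational functions. They continue analytically along every path that avoids the poles, and they have at most power growth at the poles and at infinity. By uniqueness they are single-valued. Hence they are rational.

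We now use induction on $N$. If $N=0$, then $V=\hV$. Otherwise $\ker A$ is a non-zero finite-dimensional space invariant under $H$, so it contains a formal eigenfunction $\psi$, with eigenvalue $\la_1$ say. Divide on the right:
\[
 A=A_0(H-\la_1)+qD+p,\qquad p,q\in\CC(x).
\]
The remainder is not zero, since $A_0$ would otherwise be an intertwiner of lower order. Hence $m=\psi'/\psi=-p/q$ is rational. Write $A=A_1(D-m)$ and $H_1=H-2m'$. Then $(D-m)H=H_1(D-m)$, so $A_1H_1=\hH A_1$, and $A_1$ has order $N-1$.
\end{proof}

\begin{prop}\label{prop:easy}
Darboux equivalent confining potentials share all but finitely many eigenvalues.
\end{prop}

\begin{proof}
Let $A$ be the composite intertwiner. Its coefficients are rational, and by \eqref{eq:rec} they have no real poles. The bound states of $H$ are Schwartz functions, so $A$ maps each of them either to zero or to a bound state of $\hH$ with the same eigenvalue. The first case occurs finitely often, because $\ker A$ is finite-dimensional. The reverse inclusion follows by symmetry.
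\end{proof}

\section{Stokes multipliers}
\label{sec:stokes}

This section concerns only the germ of the potential at infinity, which may be complex. Fix an even integer $d\geq2$ and put
\[
 n=d+2,\qquad \om=e^{2\pi i/n},\qquad \theta=\frac{4\pi}{n},\qquad \rho=\frac12+\frac1d .
\]
Then $\om^2=e^{i\theta}$, $\rho\theta=2\pi/d$ and
\begin{equation}\label{eq:angle}
 \pi/\rho=2\pi-\theta .
\end{equation}
We set $\chi=1$ if $d=2$ and $\chi=0$ if $d\geq4$.

\subsection{Definition of the Stokes multipliers}

\begin{definition}
A \emph{normalized germ} of degree $d$ is a function $V=x^d+O(x^{d-2})$ that is holomorphic for large $|x|$.
\end{definition}

Take $R$ so large that $V$ is holomorphic and $|x^{-d}V-1|<\frac12$ for $|x|\ge R$. When several germs are compared we use the same $R$ for all of them. On the Riemann surface of $\log x$ over $|x|\geq R$, let
\[
 \Theta(x,\la)=\int_R^x\sqrt V\,dx-\frac{\chi\la}{2}\log x,\qquad \sqrt V\sim x^{d/2}.
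\]
The $j$-th \emph{Stokes sector} is $|\arg x-2\pi j/n|<\pi/n$. By the standard theory of irregular singular points \cite{Si75,Ol74}, for each $j\in\Z$ the equation $H\psi=\la\psi$ has a unique solution with
\begin{equation}\label{eq:psij}
 \psi_j(x,\la)\sim \frac{e^{i\pi(2j-1)/4}}{\sqrt2}\,V^{-1/4}\exp\big(-(-1)^j\Theta(x,\la)\big)
\end{equation}
as $x\to\infty$ in the $j$-th Stokes sector. It is entire in $\la$. Formula \eqref{eq:psij} may be differentiated, and it stays valid for $|\arg x-2\pi j/n|<3\pi/n$. The constants were chosen so that $\Wr[\psi_j,\psi_{j+1}]=1$.

\begin{definition}
The \emph{Stokes multipliers} of $V$ are the entire functions $s_j(\la)=\Wr[\psi_{j-1},\psi_{j+1}]$. We also put $t_j(\la)=\Wr[\psi_{j-1},\psi_{j+2}]$.
\end{definition}

It follows that
\begin{equation}\label{eq:st}
 \psi_{j-1}+\psi_{j+1}=s_j\psi_j,\qquad s_js_{j+1}=1+t_j .
\end{equation}
The rotated germ $V^{[j]}(x)=\om^{2j}V(\om^jx)$ is again normalized. Comparing the conditions \eqref{eq:psij} for $V$ and $V^{[j]}$ gives
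\begin{equation}\label{eq:rot}
 s_j(\la)=C_j\,e^{-(-1)^j\chi i\pi j\la/2}\,s_0^{[j]}(\om^{2j}\la),\qquad t_j(\la)=t_0^{[j]}(\om^{2j}\la),
\end{equation}
with constants $C_j\neq0$. The exponential factor does not depend on $V$.

\subsection{Behaviour at high energy}

All our estimates come from the Liouville--Green approximation \cite[Chapter~6, Theorem~11.1]{Ol74}, which we use in the following form. Put $f=V-\la$. A path from $x$ to infinity in the $j$-th Stokes sector is \emph{progressive} if $f\neq0$ on it and $\re\int\sqrt f$ increases along it, for a continuous branch of the root. Let $\cV=\int|f^{-1/4}(f^{-1/4})''|\,|dx|$, taken along the path. If $\cV$ is small, then
\begin{equation}\label{eq:LG}
 \psi_j(x)=C f(x)^{-1/4}e^{J_j(x)}\big(1+O(\cV)\big),\qquad
 \frac{\psi_j'}{\psi_j}=-\sqrt f\,\big(1+O(\cV)\big)-\frac{f'}{4f},
\end{equation}
where $|C|=2^{-1/2}$ and
\[
 J_j(x)=\lim_{y\to\infty}\Big(\int_x^y\sqrt f\,dx-(-1)^j\Theta(y,\la)\Big).
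\]

For $0<\arg\la<2\pi$ define, with principal branches,
\[
 L(\la)=\begin{cases}
 (-\la)^\rho\displaystyle\int_0^\infty\big(\sqrt{u^d+1}-u^{d/2}\big)\,du, & d\geq4,\\[6pt]
 \frac14\la\big(\log(-\la/4)-1\big), & d=2,
 \end{cases}
\]
and put $L_j(\la)=L(\om^{2j}\la)+(-1)^j\chi i\pi j\la/4$.

\begin{lem}\label{lem:fixed}
Let $V$ be a normalized germ.
\begin{enumerate}
\item[(a)] For fixed $x$, the functions $\psi_j$ and $\psi_j'$ have order at most $\rho$ in $\la$.
\item[(b)] For fixed $x$, in the sector $0<\arg(\om^{2j}\la)<2\pi$ we have $|\psi_j|+|\psi_j'|\leq\exp(\re L_j+O(|k|))$.
\item[(c)] Let $|j|\leq1$ and let $x$ lie in a small disc about a point $x_0>R$. In the same sector, uniformly in $x$,
\[
 \log\psi_j=L_j+O(|k|),\qquad \psi_j'/\psi_j=-\om^{-j}(-\om^{2j}\la)^{1/2}\,(1+o(1)).
\]
If $\hV$ is a normalized germ with $V-\hV=O(x^{d/2-1})$, then also $\log(\hpsi_j/\psi_j)=O(\log|\la|)$.
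\end{enumerate}
\end{lem}

\begin{proof}
For large $C$, the part $|x|\geq C|\la|^{1/d}$ of the ray $\arg x=2\pi j/n$ is progressive for every $\arg\la$. At its endpoint, \eqref{eq:LG} bounds $\psi_j$ and $\psi_j'$ by $\exp O(|\la|^\rho\log|\la|)$. This endpoint is joined to a fixed $x$ by a path of length $O(|\la|^{1/d})$ on which $f=O(\la)$. Gronwall's inequality along that path contributes a factor $\exp O(|\la|^\rho)$. This proves (a).

For (c) use the path $x+\om^ju$, $u\geq0$, and put $\mu=-\om^{2j}\la$. On this path
\[
 \om^{2j}f=u^d+\mu+e(u),\qquad e(u)=O(1+u^{d-1}).
\]
Since $|\arg\mu|\leq\pi-\eta$, the modulus of $u^d+\mu$ is comparable to $u^d+|\mu|$, and $e$ is uniformly small relative to it. So the path is progressive and $\cV=O(|\la|^{-\rho})$. For $d\geq4$,
\[
 J_j(x)=\int_0^\infty\Big(\sqrt{u^d+e+\mu}-\sqrt{u^d+e}\Big)du+O(1).
\]
For $d=2$ one integrates up to $u=T$, adds $\frac12(-1)^j\la\log(\om^jT)$ and lets $T\to\infty$. In both cases the value for $e=0$ is $L_j$. Dropping $e$ changes the integrand by $O(|k|)$ for bounded $u$, and by $O(u^{d/2-1}\min(1,|\la|u^{-d}))$ for large $u$. It therefore changes the integral by $O(|k|)$. Similarly, replacing $V$ by $\hV$ changes the integrand by $O((1+u)^{-1}\min(1,|\la|u^{-d}))$ and the integral by $O(\log|\la|)$. Now (c) follows from \eqref{eq:LG}.

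The same computation applies, for any $j$, at the point $R\om^j$ of argument $2\pi j/n$. Gronwall's inequality on a fixed path from that point to $x$ gives (b).
\end{proof}

The estimate for $s_0$ and $t_0$ needs other paths. Let $w=V^{1/d}\sim x$, and write the inverse function as a convergent series
\begin{equation}\label{eq:inverse}
 x=\sum_{l\geq0}e_lw^{1-l},\qquad e_0=1,\quad e_1=0.
\end{equation}

\begin{lem}\label{lem:stokes}
In the sector $|\varphi|<\pi$, the function $s_0$ does not vanish and
\begin{equation}\label{eq:s0}
 \log s_0=O(\log|\la|)+\begin{cases}
 \sum_{l=0}^{d/2}\gamma_le_l\la^{\rho-l/d}, & d\geq4,\\
 2L(-\la), & d=2.
 \end{cases}
\end{equation}
The $\gamma_l$ depend only on $d$, with $\gamma_0>0$ and $\gamma_l\neq0$ for $2\leq l\leq d/2$. If $d\geq4$, then in the sector $|\varphi+\theta/2|<\pi$ the function $t_0$ does not vanish and
\begin{equation}\label{eq:t0}
 \log t_0=2\gamma_0\cos(\pi/d)\,(e^{i\theta/2}\la)^\rho+o(|\la|^\rho).
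\end{equation}
\end{lem}

\begin{proof}
Put $w=\la^{1/d}z$ and $\xi(z)=\int_0^z\sqrt{1-u^d}\,du$. Then
\begin{equation}\label{eq:flat}
 \sqrt f\,dx=\pm i\la^\rho\,\frac{dx}{dw}\,d\xi,
\end{equation}
and $dx/dw\to1$ uniformly as $\la\to\infty$, provided that $z$ stays away from $0$.

Let $K_l=\xi(e^{2\pi il/d})=e^{2\pi il/d}\xi(1)$. These points are the vertices of a regular $d$-gon, which is a segment if $d=2$. On the wedge $2\pi l/d<\arg z<2\pi(l+1)/d$, the function $\xi$ is a Schwarz--Christoffel map. Its image is bounded by the segments $[0,K_l]$ and $[0,K_{l+1}]$ and by two rays, with interior angle $3\pi/2$ at $K_l$ and at $K_{l+1}$. The image therefore contains the triangle with vertices $0,K_l,K_{l+1}$ and the whole half-plane beyond the side $[K_l,K_{l+1}]$. At infinity in this wedge,
\begin{equation}\label{eq:args}
 \tfrac n2\arg z=\arg\xi+\tfrac\pi2+l\pi+o(1).
\end{equation}

Let $a=1$, or let $a=2$ and $d\geq4$. Take a direction $\beta$ with
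\begin{equation}\label{eq:beta}
 \Big|\beta-\frac\pi2-\frac{(a-1)\pi}{d}\Big|<\frac\pi d .
\end{equation}
The linear function $\re(\xi e^{-i(\beta-\pi/2)})$ is positive at $K_0,\dots,K_{a-1}$, and is strictly larger there than at the other vertices. Hence some line of direction $\beta$ strictly separates $K_0,\dots,K_{a-1}$ from $0$ and from the other vertices. It lifts to a path $\Gamma$ in the $z$-plane that runs through the wedges $l=-1,\dots,a-1$, and that stays at positive distance from $0$ and from the roots of $z^d=1$.

Suppose that
\begin{equation}\label{eq:prog}
 |\beta+\rho\varphi-\pi/2|<\pi/2 .
\end{equation}
We have $\frac n2\arg x=\frac n2\arg z+\rho\varphi+o(1)$. Applying \eqref{eq:args} with $\arg\xi=\beta-\pi$ and with $\arg\xi=\beta$, we see that the image of $\Gamma$ on the $x$-surface runs from the Stokes sector $-1$ to the Stokes sector $a$. Split it at a point $x_*$ corresponding to a fixed $z$. By \eqref{eq:flat} and \eqref{eq:prog} both halves are progressive, for opposite branches of $\sqrt f$. Scaling gives $\cV=O(|\la|^{-\rho})$. By \eqref{eq:LG}, the Wronskian $\Wr[\psi_{-1},\psi_a]$ does not vanish and
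\[
 \log\Wr[\psi_{-1},\psi_a]=J_{-1}(x_*)+J_a(x_*)+O(1).
\]
As $\beta$ ranges over \eqref{eq:beta}, the sectors \eqref{eq:prog} cover exactly $|\varphi+(a-1)\theta/2|<\pi$.

To evaluate the right-hand side, insert $dx=\sum(1-l)e_lw^{-l}dw$ both in $\int\sqrt f\,dx$ and in $\Theta$. The term $l=d/2+1$ contributes $O(\log|\la|)$, and the later terms together contribute $O(1)$. For $d\geq4$, a term with $l\leq d/2$ contributes a constant multiple of $e_l\la^{\rho-l/d}$. When $a=1$ we collapse $\Gamma$ onto $[1,\infty)$ and find that this constant is
\[
 \gamma_l=2(l-1)\,\mathrm{f.p.}\!\int_1^\infty z^{-l}\sqrt{z^d-1}\,dz=\frac{2(l-1)}{d}\,B\Big(\frac ld-\rho,\frac32\Big),
\]
where f.p.\ denotes the finite part. The beta function is negative because $-1<l/d-\rho<0$. For $d=2$ the term $l=0$ contributes
\[
 -2\la\lim_{Z\to\infty}\Big(\int_1^Z\sqrt{z^2-1}\,dz-\frac{Z^2}2+\frac12\log(\la^{1/2}Z)\Big)=2L(-\la).
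\]
This proves \eqref{eq:s0}.

When $a=2$ we obtain $\log t_0=C\la^\rho+o(|\la|^\rho)$ for a constant $C$. Near the ray $\varphi=-\theta/2$, formulas \eqref{eq:s0} and \eqref{eq:rot} show that $\log(s_0s_1)$ is given by the right-hand side of \eqref{eq:t0}, whose real part is positive there. Since $t_0=s_0s_1-1$, this identifies $C$.
\end{proof}

Call a function \emph{exponentially small} if it is $O(e^{-\eta|\la|^\rho})$ for some $\eta>0$.

\begin{cor}\label{cor:small}
For every even $d\geq2$ and every $j$, the function $t_j$ is exponentially small in the sector $\pi-\theta<\arg(\om^{2j}\la)<\pi-\theta/2$.
\end{cor}

\begin{proof}
By \eqref{eq:rot} we may take $j=0$. For $d\geq4$ use \eqref{eq:t0}: by \eqref{eq:angle}, $\pi/2<\rho(\varphi+\theta/2)<\pi$ in this sector. For $d=2$ we have $L_{-1}+L_2=i\pi\la/2$ in the upper half-plane, and Lemma~\ref{lem:fixed}(b) applies to $t_0=\Wr[\psi_{-1},\psi_2]$.
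\end{proof}

\subsection{Intertwining operators from one Stokes multiplier}

The next proof is modelled on the Liouville argument for the Borg--Marchenko theorem \cite{Be01}. Its first step is close to the recovery of coefficients in \cite{Sh05}.

\begin{prop}\label{prop:borg}
Let $V,\hV$ be normalized germs of degree $d$, and suppose that $s_0/\hs_0=P/\hat P$ for non-zero polynomials $P,\hat P$. Then there is a differential operator $A$, with holomorphic coefficients on a disc, such that
\[
 AH=\hH A,\qquad A\psi_0=\hat P(\la)\hpsi_0,\qquad A\psi_{\pm1}=P(\la)\hpsi_{\pm1}.
\]
If $s_0/\hs_0$ is constant, then $V=\hV$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:half}
 V-\hV=O(x^{d/2-1}).
\end{equation}
For $d=2$ this is part of the normalization. For $d\geq4$ we have $\log(s_0/\hs_0)=O(\log|\la|)$, so \eqref{eq:s0} gives $e_l=\hat e_l$ for $l\leq d/2$. The two series \eqref{eq:inverse} then differ by $O(w^{-d/2})$, which implies \eqref{eq:half}.

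Put $g_0=\hat P\hpsi_0$ and $g_{\pm1}=P\hpsi_{\pm1}$. By hypothesis $g_{-1}+g_1=s_0g_0$, which is the relation \eqref{eq:st} satisfied by the $\psi_j$. Hence the functions
\[
 p=g_j\psi_{j+1}'-g_{j+1}\psi_j',\qquad q=g_{j+1}\psi_j-g_j\psi_{j+1}
\]
are the same for $j=-1$ and for $j=0$. They satisfy $p\psi_l+q\psi_l'=g_l$ for $l=-1,0,1$, and they are entire of order at most $\rho$ in $\la$.

Let $x$ lie in the disc of Lemma~\ref{lem:fixed}(c). On a ray with $-\theta<\varphi<0$, the logarithmic derivatives of $\psi_0$ and $\psi_1$ are asymptotic to $-ik$ and $ik$. Their Wronskian is $1$, so $\psi_0\psi_1=O(1/k)$. By \eqref{eq:half} and Lemma~\ref{lem:fixed}(c), the ratios $g_l/\psi_l$ are bounded by a power of $|\la|$. So are $p$ and $q$ on this ray. The same holds on a ray with $0<\varphi<\theta$, using $\psi_{-1}$ and $\psi_0$.

The four rays $\varphi=\pm\theta/4,\pm3\theta/4$ divide the plane into sectors of opening less than $\pi/\rho$, by \eqref{eq:angle}. By the Phragm\'en--Lindel\"of and Liouville theorems, $p=\sum p_l(x)\la^l$ and $q=\sum q_l(x)\la^l$ are polynomials in $\la$, of degree bounded uniformly in $x$. The operator $A=\sum_l(p_l+q_lD)H^l$ maps $\psi_j$ to $g_j$ for $|j|\le1$. Hence $\hH A-AH$ annihilates every formal eigenfunction of $H$, and so it is zero.

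If $P$ and $\hat P$ are constants, exchange the two germs to obtain $\hat A$. Then $\hat AA$ is the non-zero constant $P\hat P$. So $A$ has order zero, it is constant by \eqref{eq:rec}, and $V=\hV$.
\end{proof}

\section{Spectral determinants}
\label{sec:det}

In this section $V$ and $\hV$ are confining rational potentials of the same degree $d$, both normalized. We write $\psi_j^+,s_j^+,t_j^+$ for the objects attached to the germ $V(x)$. We write $s_j^-,t_j^-$ for those attached to the germ $V(-x)$, and $\psi^-_j(x)$ for the solution \eqref{eq:psij} of that germ evaluated at $-x$. The $\psi_j^\pm$ solve $H\psi=\la\psi$, and we continue them from $x=\pm R$ along the real axis. For real $x$ and $\la$,
\begin{equation}\label{eq:real}
 \overline{\psi_j^\pm}=c_j\psi_{-j}^\pm,\qquad\text{with constants $c_j$ of modulus one.}
\end{equation}

Put
\[
 \Delta_{j,l}=\Wr[\psi_j^+,\psi_l^-],\qquad \Delta=\Delta_{0,0},\qquad S=s_0^+s_0^- .
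\]
The \emph{spectral determinant} $\Delta$ is entire of order at most $\rho$. Its zeros are the eigenvalues of $H$, and they are simple. Relation \eqref{eq:st} and the Pl\"ucker identity give
\begin{align}
 \label{eq:sum} \Delta_{1,1}+\Delta_{1,-1}+\Delta_{-1,1}+\Delta_{-1,-1}&=S\Delta,\\
 \label{eq:plucker} \Delta_{1,1}\Delta_{-1,-1}-\Delta_{1,-1}\Delta_{-1,1}&=-S.
\end{align}
Replacing $V(x)$ by $V(-x)$ exchanges the superscripts $\pm$, transposes $\Delta_{j,l}$, and preserves $\Delta$ and $S$.

\subsection{Propagation of smallness}

We consider functions that are holomorphic for large $|\la|$ in each closed subsector of an open sector. Such a function $F$ is \emph{subexponential} if $\log|F|\leq o(|\la|^\rho)$.

\begin{lem}\label{lem:PL}
Let $F$ be such a function, and fix a ray inside the sector.
\begin{enumerate}
\item[(a)] If $F$ has polynomial growth and is flat on the ray, then it is flat in the sector.
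\item[(b)] If $F$ is subexponential, is exponentially small on the ray, and the sector has opening greater than $\pi/\rho$, then $F=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply the two-constants theorem in the part $T/2<|\la|<2T$ of a subsector, slit along the ray. Seen from points with $|\la|=T$ in a smaller subsector, the slit has harmonic measure bounded below independently of $T$. This proves (a). In case (b) it shows that $F$ is exponentially small on a closed sector of opening greater than $\pi/\rho$. Such a function vanishes, by Watson's uniqueness theorem \cite[Chapter~XI]{HS99}.
\end{proof}

We also need the following consequence of the Ramis--Sibuya theorem \cite[Chapter~XI]{HS99}. Suppose that finitely many sectors cover a punctured neighbourhood of $\zeta=0$, and that only consecutive ones overlap. Let $f_j$ be holomorphic on the $j$-th sector, with zero asymptotic expansion, and let $f_j-f_{j+1}=O(\exp(-\eta|\zeta|^{-\nu}))$ on the overlaps. Then the expansions are of Gevrey order $1/\nu$, and consequently $f_j=O(\exp(-\eta'|\zeta|^{-\nu}))$ on closed subsectors, for some $\eta'>0$.

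\subsection{The product of the two Stokes multipliers}

The next lemma says that at high energy the bounded part of the line reflects very little.

\begin{lem}\label{lem:origin}
In the sector $0<\varphi<2\pi$ we have $\log\Delta=2L+O(|k|)$. There is $\delta\in(0,\theta)$ such that, for $j=\pm1$,
\[
 \log\Delta_{j,j}=2L_j+O(|k|)\qquad\text{in the sector }|\varphi|<\delta .
\]
Moreover, $\Delta_{j,-j}/\Delta_{j,j}=O(e^{-\eta k})$ as $\la\to+\infty$.
\end{lem}

\begin{proof}
For $0<\varphi<2\pi$ the two real half-lines are progressive. As in Lemma~\ref{lem:fixed}(c), $\log\psi_0^\pm(0)=L+O(|k|)$, and the logarithmic derivatives at $0$ are asymptotic to $\mp(-\la)^{1/2}$. This gives the first statement.

Choose $\delta$ so small that $x_0e^{\pm i\delta}$ lie in the disc of Lemma~\ref{lem:fixed}(c), and that $V$ has no poles within distance $2\delta x_0$ of the real axis. Let $j=\pm1$ and $|x|\leq\eta$. Join $x$ to $x_0e^{ij\delta}$ by a segment, and continue along the ray of direction $\om^j$. On the segment $\sqrt f=-ijk(1+o(1))$. So this path is progressive for $|\varphi|<\delta$, if $\eta$ is small. Applying \eqref{eq:LG} to $V(x)$ and to $V(-x)$, we get
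\[
 \log\psi_j^\pm=L_j+O(|k|),\qquad (\psi_j^\pm)'/\psi_j^\pm=\pm ijk\,(1+o(1)),\qquad |x|\leq\eta .
\]
Hence $\Delta_{j,j}=-2ijk\,\psi_j^+(0)\psi_j^-(0)(1+o(1))$, which is the second statement.

For $\la>0$, the product $\psi_j^+\psi_{-j}^-$ has logarithmic derivative $2ijk(1+o(1))$ on this disc. Its value at $x=ij\eta$ is therefore $e^{-2\eta k(1+o(1))}$ times its value at $0$. Evaluating the Wronskian at $ij\eta$ gives $\Delta_{j,-j}=\psi_j^+(0)\psi_{-j}^-(0)\,O(e^{-\eta k})$. The last statement now follows from \eqref{eq:real}.
\end{proof}

\begin{prop}\label{prop:product}
Suppose that $\Delta/(r\hD)-1$ is flat as $\la\to-\infty$, for some non-zero rational function $r$. Then
\begin{equation}\label{eq:product}
 r^2S=\hat S,\qquad (1+t_0^+)(1+t_0^-)=(1+\hatt_0^+)(1+\hatt_0^-).
\end{equation}
\end{prop}

\begin{proof}
We first prove that $r^2S/\hat S-1$ is flat as $\la\to+\infty$. By Lemmas~\ref{lem:origin} and~\ref{lem:PL}(a), a branch of $\log(\Delta/(r\hD))$ is flat in the whole sector $0<\varphi<2\pi$. Near the positive axis the definition of $L_j$ gives $L_1-L_{-1}=-iC\la^\rho$ with $C>0$. By Lemmas~\ref{lem:fixed}(b) and~\ref{lem:origin}, the term $\Delta_{j,j}$ therefore dominates the other three in \eqref{eq:sum} exponentially when $0<j\varphi<\delta$. It follows that a branch of
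\[
 \log\frac{\Delta_{j,j}/S}{r\,\hD_{j,j}/\hat S}
\]
is flat there. By Lemmas~\ref{lem:stokes} and~\ref{lem:origin}, this function is holomorphic and of polynomial growth in the sector $|\varphi|<\delta$. So it is flat on the positive axis too. On that axis, \eqref{eq:plucker} and Lemma~\ref{lem:origin} give $\Delta_{1,1}\Delta_{-1,-1}=-S(1+O(e^{-\eta k}))$, and likewise for $\hV$. Adding the cases $j=1$ and $j=-1$ proves the claim.

Next, put
\[
 F_j=r^{2(-1)^j}\,\frac{s_j^+s_j^-}{\hs_j^+\hs_j^-},\qquad j\geq0 .
\]
We regard $F_j$ as a function on the sector $|\varphi_j|<\pi$ of the Riemann surface of $\log\la$, where $\varphi_j=\varphi-j(2\pi-\theta)$ is an argument of $\om^{2j}\la$. By \eqref{eq:rot} and Lemma~\ref{lem:stokes}, $f_j=(-1)^j\log F_j$ is holomorphic and of polynomial growth there. By \eqref{eq:st},
\begin{equation}\label{eq:FF}
 F_jF_{j+1}=\frac{(1+t_j^+)(1+t_j^-)}{(1+\hatt_j^+)(1+\hatt_j^-)} .
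\end{equation}
The sector $\pi-\theta<\varphi_j<\pi-\theta/2$ lies in the domains of both $f_j$ and $f_{j+1}$. By Corollary~\ref{cor:small}, we can choose the branches successively so that $f_j-f_{j+1}$ is exponentially small in it, starting from the branch of $f_0$ that is flat on the positive axis. By Lemma~\ref{lem:PL}(a) and induction, every $f_j$ is flat in its sector.

By \eqref{eq:rot}, $F_{j+n}$ is a constant multiple of $F_j$. The constant is $1$, since both functions tend to $1$. Moreover $n(2\pi-\theta)=2\pi d$. So $f_0,\dots,f_{n-1}$ form a cyclic family in the plane of $\zeta=\la^{-1/d}$. Restrict $f_j$ to the sector
\[
 -\pi+\theta/8<\varphi_j<\pi-\theta+\theta/4 .
\]
These sectors cover a punctured neighbourhood of $\zeta=0$, and on their overlaps $f_j-f_{j+1}=O(\exp(-\eta|\zeta|^{-d\rho}))$. By the Ramis--Sibuya theorem, $f_j$ is exponentially small on the ray $\varphi_j=0$. Its original sector has opening $2\pi>\pi/\rho$, so $f_j=0$ by Lemma~\ref{lem:PL}(b). The identities $F_0=1$ and $F_0F_1=1$ are \eqref{eq:product}.
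\end{proof}

\subsection{Separation of the two ends}

It remains to pass from the products \eqref{eq:product} to their factors. This is the step where the reflection $x\mapsto-x$ enters.

\begin{prop}\label{prop:sep4}
Let $d\geq4$ and suppose that \eqref{eq:product} holds. Then $t_0^+=\hatt_0^+$ or $t_0^+=\hatt_0^-$.
\end{prop}

\begin{proof}
The second identity in \eqref{eq:product} can be written as
\[
 \frac{t_0^+t_0^-}{\hatt_0^+\hatt_0^-}-1=\frac{\hatt_0^++\hatt_0^--t_0^+-t_0^-}{\hatt_0^+\hatt_0^-}.
\]
By \eqref{eq:t0}, the left-hand side is subexponential in the sector $|\varphi+\theta/2|<\pi$, and the right-hand side is exponentially small on its bisector. By Lemma~\ref{lem:PL}(b) both sides vanish. Thus the pairs $t_0^\pm$ and $\hatt_0^\pm$ have the same sum and the same product, so $(t_0^+-\hatt_0^+)(t_0^+-\hatt_0^-)=0$. One of these two entire factors is zero.
\end{proof}

For $d=2$ the estimate \eqref{eq:t0} is not available, because the complex poles affect the growth of $t_0$. In its place we use the exact equality of the determinants.

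\begin{prop}\label{prop:sep2}
Let $d=2$ and suppose that $\Delta=r\hD$ for a rational function $r$. Then $t_0^+=\hatt_0^+$ or $t_0^+=\hatt_0^-$.
\end{prop}

\begin{proof}
Here $\rho=1$. Put $X=e^{i\pi\la/2}$. We use the following observation twice. If a finite sum $\sum a_jX^j$ vanishes, and the $a_j$ are subexponential in the plane cut along a real half-axis, then every $a_j$ is zero. Indeed, the lowest coefficient is exponentially small on the ray $\varphi=\pi/2$, so it vanishes by Lemma~\ref{lem:PL}(b), and we can repeat the argument.

By Lemmas~\ref{lem:fixed}(b) and~\ref{lem:stokes}, the functions $e^{2L(-\la)}X^{(j+l)/2}\Delta_{j,l}/S$, $j,l=\pm1$, are subexponential for $|\varphi|<\pi$. Insert \eqref{eq:sum} in $\Delta=r\hD$, and use $r^2S=\hat S$ from Proposition~\ref{prop:product}. The observation gives
\[
 r\Delta_{j,j}=\hD_{j,j}\quad(j=\pm1),\qquad r(\Delta_{1,-1}+\Delta_{-1,1})=\hD_{1,-1}+\hD_{-1,1}.
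\]
By \eqref{eq:plucker} we also have $r^2\Delta_{1,-1}\Delta_{-1,1}=\hD_{1,-1}\hD_{-1,1}$. After replacing $\hV(x)$ by $\hV(-x)$ if necessary, $r\Delta_{j,l}=\hD_{j,l}$ for all $j,l=\pm1$. We shall show that $t_0^+=\hatt_0^+$ in this case.

Put $Q_j=\Delta_{j,0}$. The functions $Q_{\pm1}$ do not vanish at any eigenvalue, since there $\psi_0^-$ is a multiple of $\psi_0^+$. From $s_0^-Q_j=\Delta_{j,1}+\Delta_{j,-1}$ we get
\begin{equation}\label{eq:Q}
 r\,s_0^-Q_{\pm1}=\hs_0^-\hat Q_{\pm1},\qquad Q_0=r\hat Q_0 .
\end{equation}
In the sector $0<\varphi<2\pi$ the functions
\[
 p_\pm=X^{\mp1}\frac{Q_{\pm2}}{Q_0},\qquad u=X^{-2}\frac{s_1^+}{s_{-1}^+},\qquad g=\frac{s_1^+}{XQ_0}
\]
are subexponential, by \eqref{eq:rot} and Lemmas~\ref{lem:fixed}(b), \ref{lem:stokes} and~\ref{lem:origin}. By \eqref{eq:st},
\begin{equation}\label{eq:sQ}
 s_{\pm1}^+Q_{\pm1}=Q_0\,(1+p_\pm X^{\pm1}).
\end{equation}
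The equality $Q_1/Q_{-1}=\hat Q_1/\hat Q_{-1}$, which follows from \eqref{eq:Q}, now reads
\[
 \hat u\,(1+p_+X)(X+\hat p_-)=u\,(1+\hat p_+X)(X+p_-).
\]
By the observation, this holds with $X$ treated as an indeterminate over the field of meromorphic functions.

Suppose that $p_+p_-$ is not identically $1$. Substituting $X=-p_-$ gives $\hat p_-=p_-$, and then $\hat u=u$ and $\hat p_+=p_+$. By \eqref{eq:sQ}, \eqref{eq:Q} and $r^2S=\hat S$,
\[
 \frac{s_1^+}{\hs_1^+}=r^2\,\frac{s_0^-}{\hs_0^-}=\frac{\hs_0^+}{s_0^+},
\]
which says that $t_0^+=\hatt_0^+$.

It remains to exclude $p_+p_-=1$, that is, $Q_2Q_{-2}=Q_0^2$. By \eqref{eq:real} we would then have $|Q_2|=|Q_{-2}|=|Q_0|$ on the real axis. The zeros of $Q_0$ are real and simple, so $p_+$ and $p_-=1/p_+$ would be entire functions of order at most one. Hence $p_+=Ce^{a\la}$. Here $a=0$ because $p_+$ is subexponential in the cut plane, and $|C|=1$. By \eqref{eq:sQ},
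\[
 g=\frac{s_1^+}{XQ_0}=\frac{1+CX}{XQ_1}.
\]
The two denominators have no common zero, so $g$ is a non-zero entire function of order at most one. It is subexponential in the cut plane, and the Phragm\'en--Lindel\"of theorem in a narrow sector about the positive axis shows that it has zero exponential type. On the other hand, $s_0^-Q_1=\Delta_{1,1}+\Delta_{1,-1}$ does not vanish for large $\la>0$, by Lemma~\ref{lem:origin}. So $g$ vanishes at all large positive zeros of $1+CX$, which form an arithmetic progression. This contradicts Jensen's formula.
\end{proof}

\section{Isospectral rational potentials}
\label{sec:main}

We now drop the normalization and state the main results.

\begin{definition}
Two confining rational potentials are \emph{almost isospectral} if the spectra of their Schr\"odinger operators in $\mathrm L^2(\R)$ differ by a finite set.
\end{definition}

\begin{thm}\label{thm:main}
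Two confining rational potentials $V$ and $\hV$ are almost isospectral if and only if $V(x)$ is Darboux equivalent to $\hV(\sigma x+c)$ for some $\sigma\in\{1,-1\}$ and $c\in\R$.
\end{thm}

The next theorem shows that the resulting classes are small.

\begin{thm}\label{thm:finite}
Let $V$ be a confining rational potential of degree $d$. Up to translation, the confining rational potentials that are almost isospectral to $V$ form a finite set if $d\geq4$, and an at most countable set if $d=2$. A path of mutually almost isospectral confining rational potentials, continuous for locally uniform convergence on $\R$, consists of translates of one potential.
\end{thm}

In degree at least four, asymptotic information is enough.

\begin{thm}\label{thm:heat}
Let $V,\hV$ be confining rational potentials, with $V$ of degree at least four. If
\[
 \Tr e^{-tH}-\Tr e^{-t\hH}=O(t^N)\quad\text{as }t\to0^+,\quad\text{for every }N,
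\]
then $H$ and $\hH$ have the same spectrum. In particular, Theorem~\ref{thm:main} applies.
\end{thm}

\begin{cor}\label{cor:unique}
Let $V$ be a confining rational potential such that $H$ has no quasi-rational formal eigenfunction. Then the only confining rational potentials almost isospectral to $V$ are $V(\pm x+c)$. This applies to every confining polynomial of degree $d\geq4$ with
\begin{equation}\label{eq:crit}
 |\nu|-d/4\notin\Nz,
\end{equation}
where $\nu$ is the coefficient of $x^{-1}$ in the expansion of $\sqrt V$ at infinity.
\end{cor}

\begin{remark}
Darboux transformations cannot be left out of Theorem~\ref{thm:main}, even for polynomials with exactly equal spectra. An example is given in Section~\ref{sec:examples}.
\end{remark}

\subsection{Proof of theorems}

The results of the previous sections fit together as follows.
\begin{enumerate}
\item[1.] The spectrum determines $\Delta$ up to a rational factor.
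\item[2.] By Proposition~\ref{prop:product}, $\Delta$ determines the product $(1+t_0^+)(1+t_0^-)$.
\item[3.] By Propositions~\ref{prop:sep4} and~\ref{prop:sep2}, it determines $t_0^+$, up to a reflection of the potential.
\item[4.] The function $t_0^+$ determines $s_0^+$ up to a rational factor.
\item[5.] By Propositions~\ref{prop:borg} and~\ref{prop:local}, $s_0^+$ determines the Darboux class.
\end{enumerate}
From now on we omit the superscript $+$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One implication is Proposition~\ref{prop:easy}. For the other, let $V$ and $\hV$ be almost isospectral. If $V\sim\kappa x^d$, Weyl's law says that the number of eigenvalues below $\la$ is asymptotic to $C(d)\kappa^{-1/d}\la^\rho$. So $d$ and $\kappa$ are the same for both potentials. After a common rescaling of $x$ and separate real translations, both are normalized.

By Hadamard's theorem $\Delta=re^{a\la}\hD$, with $r$ rational. The first statement of Lemma~\ref{lem:origin} forces $a=0$. By Propositions~\ref{prop:product}, \ref{prop:sep4} and~\ref{prop:sep2}, we have $t_0=\hatt_0$ after reflecting $\hV$ if necessary. By \eqref{eq:st}, this means that
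\begin{equation}\label{eq:h}
 h:=\frac{s_0}{\hs_0}=\frac{\hs_1}{s_1}.
\end{equation}
Apply Lemma~\ref{lem:stokes} to the first quotient for $|\varphi|<\pi$, and, by way of \eqref{eq:rot}, to the second for $|\varphi+\theta|<\pi$. These two sectors cover all directions. Hence $h$ has finitely many zeros and poles, and $\log|h|=o(|\la|)$ as $\la\to\infty$. So $h$ is rational. Proposition~\ref{prop:borg} provides a non-zero intertwining operator on a disc, and Proposition~\ref{prop:local} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Normalize $V$. By the preceding proof, each $\hV$ in question can be translated and reflected so that it is normalized and \eqref{eq:h} holds with $h$ rational. By the last statement of Proposition~\ref{prop:borg}, the divisor of $h$ then determines $\hV$. Since $\hs_0$ and $\hs_1$ are entire, the zeros of $h$ are among those of $s_0$ and its poles are among the zeros of $s_1$, multiplicities included. This leaves at most countably many possibilities.

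Now let $d\geq4$, and let $A$ be a non-zero intertwiner with rational coefficients. It preserves decay in each Stokes sector, so $A\psi_j=\mu_j(\la)\hpsi_j$ for every $j\in\Z$. The product $\mu_j\mu_{j+1}$ is the factor by which $A$ multiplies Wronskians, and it is independent of $j$. It is non-zero for all but finitely many $\la$. Thus $\mu_{j+1}=\mu_{j-1}$, and \eqref{eq:st} gives $\mu_js_j=\mu_{j+1}\hs_j$. Consequently $s_j/\hs_j=h^{(-1)^j}$ for all $j$. The zeros of $h$ are therefore common zeros of $s_0$ and $s_2$, and its poles are common zeros of $s_{-1}$ and $s_1$. By Lemma~\ref{lem:stokes}, the arguments of the large zeros of $s_j$ tend to $\pi-j\theta$ modulo $2\pi$. Since $0<2\theta<2\pi$, the functions $s_j$ and $s_{j+2}$ have finitely many common zeros. So there are finitely many possible divisors.

For the last statement, the translates of a confining potential form a closed set for locally uniform convergence. A path as in the statement therefore divides its parameter interval into at most countably many disjoint closed sets. By Sierpi\'nski's theorem only one of them is non-empty.
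\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
The leading term of the heat trace determines $d$ and $\kappa$, so we may normalize both potentials. As $\rho<1$, the determinant $\Delta$ has genus zero. For $\la$ below both spectra we thus have
\[
 \frac{d}{d\la}\log\frac{\Delta}{\hD}=-\int_0^\infty e^{\la t}\big(\Tr e^{-tH}-\Tr e^{-t\hH}\big)\,dt ,
\]
and the right-hand side is flat as $\la\to-\infty$. So the hypothesis of Proposition~\ref{prop:product} holds with a constant $r$. Proposition~\ref{prop:sep4} and the rest of the proof of Theorem~\ref{thm:main} show that $V(x)$ is Darboux equivalent to $\hV(\pm x)$. By Proposition~\ref{prop:easy}, the difference of the heat traces is then a finite sum of terms $\pm e^{-t\la}$ with distinct $\la$. It vanishes to infinite order at $t=0$, so the sum is empty.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
The first step of a rational Darboux transformation needs a quasi-rational formal eigenfunction, so the first statement follows from Theorem~\ref{thm:main}. Let $V$ be a polynomial of degree $d\geq4$, and let $W$ be the polynomial part of $\sqrt V$. Suppose that $m\in\CC(x)$ solves $m'+m^2=V-\la$. Every finite pole of $m$ is simple with residue one, while at infinity
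\[
 m=\pm W+\frac{\pm\nu-d/4}{x}+O(x^{-2}).
\]
Thus $\pm\nu-d/4$ is the number of finite poles of $m$, and \eqref{eq:crit} fails.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Polynomial potentials}

For the quartic oscillator
\[
 V=x^4+ax^2+bx+c
\]
we have $\nu=b/2$. Unless $b$ is a non-zero even integer, Corollary~\ref{cor:unique} shows that the spectrum determines $V$ among all confining rational potentials, up to translation and reflection. Finitely many eigenvalues may even be left out. The same holds for every even confining polynomial whose degree is divisible by four, since then $\nu=0$.

In the other direction, take $W=x^4+x$ and the supersymmetric partners
\[
 V_\pm=W^2\pm W'=x^8+2x^5+x^2\pm(4x^3+1).
\]
Neither of the functions $\exp(\pm\int W)$ is square integrable, so $V_+$ and $V_-$ have exactly the same spectrum. The coefficients of $x^7$ and $x^5$ show that no translation or reflection takes one to the other. By Theorem~\ref{thm:main}, every isospectral pair of confining polynomials comes, up to these symmetries, from a finite chain of such factorizations with rational $W$.

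\subsection{Potentials with complex poles}

Let $\tau=x^2+x+\frac34$ and
\[
 V=\big(x^2+\tfrac14\big)^2-6x,\qquad \psi=\tau\,e^{-x^3/3-x/4}.
\]
Then $H\psi=-2\psi$, and one Darboux transformation gives the confining rational potential
\[
 \hV=\big(x^2+\tfrac14\big)^2-2x-2(\log\tau)''.
\]
It has the same spectrum as $V$, because neither $\psi$ nor $1/\psi$ is square integrable. So the restriction on $b$ above cannot be dropped. By Theorem~\ref{thm:finite}, the rational isospectral class of $V$ is nevertheless finite up to translation.

Finally, the potentials of the exceptional Hermite polynomials \cite{GGM14} are Darboux transforms of $x^2$, and they show that a class in Theorem~\ref{thm:finite} can be infinite when $d=2$. Theorem~\ref{thm:main} says that the mechanism behind them accounts for all almost isospectral confining rational potentials, whether or not any of their eigenfunctions is elementary.

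\end{document}
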